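\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{maintheorem}{Main Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator*{\ulim}{ulim}
\DeclareMathOperator{\Syz}{Syz}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\ord}{ord}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\NN}{\mathcal N}
\newcommand{\pr}{\mathfrak p}
\newcommand{\mm}{\mathfrak m}
\newcommand{\id}{\mathfrak a}
\newcommand{\frob}{\mathbf F}

\title[Tight closure in characteristic zero]{Tight closure in characteristic zero does not localize and depends on the ground field}
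\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{13A35, 03C20, 14H60}
\keywords{Tight closure, localization, Lefschetz hull, ultra-Frobenius, equational tight closure, syzygy gap}

\begin{document}

\begin{abstract}
We answer two questions of Hochster and Huneke on tight closure in equal characteristic zero, both in the negative. First, tight closure does not commute with localization, even at a single element. The counterexample is a two-generated ideal in a complete intersection of two cubics; it works for the equational, generic and non-standard closures alike, and has a counterpart in every prime characteristic. Second, the $K$-tight closure of an ideal depends on the field $K$. To separate the closures, we use Lefschetz hulls with coefficients in valuation rings.
\end{abstract}

\maketitle

\section{Introduction}

Hochster and Huneke carried tight closure over to characteristic zero in \cite{HH0}, by reduction modulo $p$; see also Hochster's appendix to \cite{Hu}. For every field $K$ of characteristic zero, they attach to an ideal $I$ in a Noetherian $K$-algebra its \emph{$K$-tight closure} $I^{*K}$. The smallest of these, $I^{*\Q}$, is the \emph{equational} tight closure. Two further notions, the \emph{generic} and the \emph{non-standard} tight closure, were defined by means of ultraproducts in \cite{SchNS,AS}. Two basic questions were left open in \cite{HH0}: does the operation commute with localization, and is it independent of $K$?

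In prime characteristic, localization was established for several classes of ideals (see \cite{AHH}), until Brenner and Monsky found a counterexample in \cite{BM}; another one is given in \cite{Bor}. These examples live in characteristic two, and they invert infinitely many elements. They decide neither the problem in characteristic zero nor the problem of inverting one element, which is discussed as an open question in \cite{Ep}. Our first result settles both.

\begin{maintheorem}\label{T:loc}
Let
\[
R:=\C[x_1,x_2,x_3,y_1,y_2,y_3]/(x_1^3+x_2^3+x_3^3,\ y_1^3+y_2^3+y_3^3),
\]
let $\mm$ be its irrelevant ideal, and let $\pr:=(x_1+x_2,x_3,y_1,y_2,y_3)$. Put
\begin{equation}\label{eq:xi}
\begin{gathered}
\xi_1:=x_2^2y_1y_3-y_2^2x_1x_3,\qquad \xi_2:=x_1^2y_2y_3-y_1^2x_2x_3,\\
\xi_3:=x_3^2y_1y_2-y_3^2x_1x_2,
\end{gathered}
\end{equation}
and let $I:=(\xi_1,\xi_2)$ and $g:=y_3\xi_3$.
\begin{enumerate}
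\item For every subfield $K\subseteq\C$, we have $g\in(IR_{x_1})^{*K}$, whereas $sg\notin I^{*K}$ for all $s\in R\setminus\pr$. In particular, $(IR_{x_1})^{*K}\neq I^{*K}R_{x_1}$.
\item If $\cl$ denotes generic or non-standard tight closure, then $g$ belongs to $\cl(IR_\pr)$, but not to $\cl(IR_\mm)R_\pr$.
\end{enumerate}
\end{maintheorem}

The same construction shows that in every prime characteristic, tight closure fails to commute with inverting one element, and differs from plus closure (Theorem~\ref{T:charp}).

As for the second question, the closest earlier work is that of Brenner and Katzman \cite{BK}. They exhibit an element lying in the tight closure modulo infinitely many primes and outside it modulo infinitely many others. This separates the closures of Hochster and Huneke from a generic tight closure, but not from each other. We do the latter.

\begin{maintheorem}\label{T:field}
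Let $\lambda,t\in\C$ be algebraically independent, and put
\begin{equation}\label{eq:D}
\begin{gathered}
D:=\C[x_1,x_2,x_3,x_4]/(x_1^8+x_2^8+x_3^8,\ x_1^8-\lambda x_2^8-x_4^8),\\
J:=(x_1^{10},x_2^{10},x_3^{14}),\qquad a:=x_1^8x_3^4x_4^5,\qquad b:=x_2^8x_3^4x_4^5,
\end{gathered}
\end{equation}
and $f:=a+tb$. Let $R:=D\otimes_\C D'$, where a prime indicates a second copy, and let $\id:=JR+J'R+ff'R$. Then $fb'\in\id^{*K}$ for every subfield $K\subseteq\C$ containing $\lambda$ and $t$, but $fb'\notin\id^{*\Q}$.
\end{maintheorem}

Since the big equational tight closure of \cite{HH0} contains every $K$-tight closure, it follows that the small and the big equational tight closure are different. Both of our rings are normal, standard graded, four-dimensional complete intersections.

Our passage to prime characteristic uses a tool from Schoutens' proof in \cite{SchPure} that pure subrings of regular rings are pseudo-rational, which builds on \cite{AS}. He maps a local ring of characteristic zero to a \emph{Lefschetz hull}, an ultraproduct of complete local rings of prime characteristic, and lets the Frobenius act there. In this way he can use information that does not survive ordinary reduction modulo $p$. We use hulls to certify that an element is \emph{not} in a closure. For Theorem~\ref{T:loc}, we show that no ultra-Frobenius, with any multiplier, takes $sg$ into $I$. For Theorem~\ref{T:field}, we modify the hull itself: in \S\ref{s:hull} its coefficient fields are replaced by discrete valuation rings. Equational tight closure persists to such a hull, but $\C$-tight closure need not. The hull that we construct in \S\ref{s:field} looks at an infinitesimal neighborhood of a divisor in the $(\lambda,t)$-plane. This divisor moves with $p$, so that no localization in characteristic zero removes it.

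The computations in prime characteristic rest on Brenner's translation of tight closure into the cohomology of syzygy bundles \cite{Br}. In \S\ref{s:loc} we apply it to the addition law of an elliptic curve. In \S\ref{s:gap} we combine it with Han's theorem on syzygy gaps; the dependence on $p$ modulo $8$ that we exploit there is the one found by Han and Monsky \cite{HM} for the Fermat quartic.

\subsection*{Open Questions}
\begin{enumerate}
\item Does tight closure in characteristic zero commute with localization in dimension three?
\item Can $I^{*K}$ differ from $I^{*\Q}$ when $K$ has transcendence degree one?
\item Are there conditions on the singularities of a ring, weaker than being of F-regular type, under which all $K$-tight closures agree?
\end{enumerate}

\section{Lefschetz Hulls}\label{s:hull}

In characteristic $p$, the letter $q$ always denotes a power $p^e$. We need two facts from \cite[Theorems 6.1 and 6.24]{HH94}. If $S$ is a reduced excellent local ring of characteristic $p$, and $c$ is a non-zero divisor such that $S_c$ is regular, then some power of $c$ is a test element. Secondly, tight closure \emph{persists} along any homomorphism from a finitely generated $\F_p$-algebra to a Noetherian ring.

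\subsection{$K$-tight closure}\label{s:K}
Let $S$ be a Noetherian algebra over a field $K$ of characteristic zero. An element $z$ lies in the \emph{direct $K$-tight closure} of an ideal $I\subseteq S$ if there exist
\begin{itemize}
\item a finitely generated subring $A\subseteq K$ and a finitely generated $A$-algebra $S_A$, with an $A$-algebra homomorphism $S_A\to S$;
\item an ideal $I_A\subseteq S_A$ mapping into $I$, and an element $z_A\in S_A$ mapping to $z$,
\end{itemize}
such that $z_A$ is in the tight closure of $I_A$ in $S_A/\mu S_A$ for every maximal ideal $\mu$ of $A$. (It is equivalent to ask this for a dense open set of $\mu$, as we may localize $A$.) By definition, $z\in I^{*K}$ if the image of $z$ is in the direct $K$-tight closure of the extension of $I$ to every complete local domain of $S$, that is, to every completed localization of $S$ modulo a minimal prime. Clearly, the direct closure is contained in $I^{*K}$. We will prove our membership statements for the direct closure, and our non-membership statements for $I^{*K}$.

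\subsection{Hulls with coefficients}
Fix a non-principal ultrafilter on a set $W$. Let $V_w$, for $w\in W$, be fields or complete discrete valuation rings of prime characteristic $p(w)$, and let
\[
\iota\colon\C\to\ulim_w V_w
\]
be a ring homomorphism. In particular, $p(w)$ tends to infinity along the ultrafilter. Representing the coefficients of a polynomial $h\in\C[X]$ by sequences, we obtain polynomials $h_w\in V_w[X]$ of bounded degree, called an \emph{approximation} of $h$. Let $R=\C[X]/(h_1,\dots,h_r)$, where the $h_i$ vanish at the origin, let $\widehat R$ be its completion at the origin, and put
\[
R_w:=V_w[[X]]/(h_{1w},\dots,h_{rw}).
\]
Elements and ideals of $R$ have approximations in the $R_w$. The next result adapts the construction in \cite[\S4]{AS}, where the $V_w$ are fields.

\begin{proposition}\label{P:hull}
After replacing $W$ by a larger index set that maps to it, compatibly with the ultrafilters, there is a homomorphism $\widehat R\to\ulim_wR_w$ sending each element of $R$ to the ultraproduct of its approximations.
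\end{proposition}

\begin{proof}
It suffices to treat $R=\C[X]$. Let $F\subseteq\C[[X]]$ be a finite subset. The $\C[X]$-algebra generated by $F$ is finitely presented. By Artin approximation \cite{Ar}, it admits a $\C[X]$-algebra homomorphism $\alpha_F$ to the Henselization of $\C[X]_{(X)}$. The finitely many power series in $\alpha_F(F)$ lie in one pointed \'etale neighborhood of the origin. Spreading this neighborhood out, we see that all their coefficients lie in a finitely generated subring $\Lambda_F\subseteq\C$.

Since $\Lambda_F$ is finitely presented, $\iota|_{\Lambda_F}$ is the ultraproduct of homomorphisms $\Lambda_F\to V_w$, defined for almost all $w$. For these $w$ we obtain homomorphisms
\[
\beta_{F,w}\colon\Z[F]\to\Lambda_F[[X]]\to V_w[[X]].
\]
Choose an ultrafilter on the set of all $F$ that contains each of the sets $\{F\mid F\supseteq F_0\}$. Declare a set of pairs $(F,w)$ to be large if, for almost all $F$, it contains $(F,w)$ for almost all $w$. This defines an ultrafilter. The map $h\mapsto\ulim_{(F,w)}\beta_{F,w}(h)$ is a ring homomorphism on $\C[[X]]$. It has the required value on polynomials, since $\alpha_F$ fixes them.
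\end{proof}

We call $\ulim_wR_w$ a \emph{Lefschetz hull with coefficients in the $V_w$}. We make no claim about its flatness when the $V_w$ are not fields.

\subsection{Generic and non-standard tight closure}
Let $S$ be a Noetherian local domain containing $\Q$, and let $\mathfrak D(S)=\ulim_wS_w$ be its Lefschetz hull in the sense of \cite{AS}. For the local ring of $R$ at the origin, this is a hull of the form just described, in which the $V_w$ are algebraically closed fields. A sequence $\varepsilon=(e_w)$ of positive integers defines an \emph{ultra-Frobenius}
\[
\frob^\varepsilon\colon S\to\mathfrak D(S)\colon\quad z\mapsto\ulim_w z_w^{p(w)^{e_w}}.
\]
An element $z$ is in the \emph{generic tight closure} of $I$ if $z_w\in I_w^*$ for almost all $w$. It is in the \emph{non-standard tight closure} of $I$ if there is a non-zero $c\in S$ with $c\,\frob^m(z)\in\frob^m(I)\mathfrak D(S)$ for all sufficiently large constant sequences $m$.

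The following is our test for non-membership.

\begin{proposition}\label{P:test}
In the situation of Proposition~\ref{P:hull}, assume that $\widehat R$ is a domain. Let $K\subseteq\C$ be a subfield, $I\subseteq R$ an ideal, and $z\in I^{*K}$. If either $K=\Q$, or each $V_w$ is an algebraic closure of a finite field, then $z_w\in I_w^*$ for almost all $w$.
\end{proposition}

\begin{proof}
Choose $A$, $S_A$, $I_A$ and $z_A$ as in \S\ref{s:K}, for the ring $\widehat R$. As $S_A$ is a finitely presented ring, the composition $S_A\to\widehat R\to\ulim_wR_w$ is the ultraproduct of homomorphisms $S_A\to R_w$. By \L o\'s' Theorem, almost all of them send $z_A$ to $z_w$, send $I_A$ into $I_w$, and send $A$ into $V_w$. Under either hypothesis, the image of $A$ is a finite field. Hence $S_A\to R_w$ factors through some $S_A/\mu S_A$ with $\mu$ maximal, and persistence gives the result.
\end{proof}

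\section{Frobenius on Curves}

Both examples use a variant, with poles, of Tango's criterion \cite{Ta} for the injectivity of Frobenius.

\begin{lemma}\label{L:curve}
Let $C$ be a smooth projective curve of genus $\gamma$ over an algebraically closed field of characteristic $p\geq4\gamma-4$. Let $B$ be a line bundle of negative degree, $Z$ an effective divisor, and $q=p^e>4\deg Z$. Then the composition
\[
H^1(C,B)\xrightarrow{\ F^e\ }H^1(C,B^q)\to H^1(C,B^q(Z))
\]
is injective.
\end{lemma}

\begin{proof}
Put $Z_j:=\lfloor Z/p^j\rfloor$ and $B_j:=B^{q/p^j}$, for $0\leq j\leq e$. Since $Z_e=0$, our map is the composition of the Frobenius maps
\[
H^1(C,B_{j+1}(Z_{j+1}))\to H^1(C,B_j(Z_j)),\qquad 0\le j<e.
\]
A rational function has zero differential exactly when it is a $p$-th power. So the sequence
\[
0\to\OO_C(Z_{j+1})\to F_*\OO_C(Z_j)\xrightarrow{\ d\ }F_*\Omega_C(2Z_j)
\]
is exact. After tensoring with $B_{j+1}$, we see that it suffices to show that $B_j\otimes\Omega_C(2Z_j)$ has no non-zero sections. Its degree is at most
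\[
-\frac{q-2\deg Z}{p^j}+2\gamma-2<-\frac p2+2\gamma-2\leq0.\qedhere
\]
\end{proof}

\section{Localization}\label{s:loc}

\subsection{The addition law}\label{s:add}
Let $k$ be a field and $E\subseteq\PP^2_k$ a smooth cubic with a rational flex $o$, which we take as origin for the group law. We assume that $(0:0:1)\notin E$ and that the first coordinate of $o$ is non-zero. Let $R$ be the tensor product of two copies of the homogeneous coordinate ring of $E$, in variables $x_i$ and $y_i$ respectively. Thus
\[
R=\bigoplus_{i,j\geq0}H^0(E\times E,\OO(i,j)).
\]
Let $\pr$ be the bihomogeneous prime generated by the $y_i$ and by the forms in the $x_i$ that vanish at $o$.

Let $\sigma\colon E\times E\to E$ be the addition, put $\NN:=\sigma^*\OO_E(1)$, and let $u_1,u_2,u_3\in H^0(\NN)$ be the pull-backs of the three coordinates. Note that $u_1$ and $u_2$ have no common zero. Choose a non-zero section $h$ of some $\OO(i,j)\otimes\NN^{-1}$, and put
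\[
\xi_\nu:=hu_\nu\in R,\qquad I:=(\xi_1,\xi_2),\qquad g:=y_3\xi_3.
\]

If the characteristic is not three, we may take the Fermat cubic with $o=(1:-1:0)$. The forms \eqref{eq:xi} are Sylvester's addition formulas for this curve (see \cite{JQ}), so they arise from such an $h$. In characteristic three, we may take $x_1^2x_3=x_2^3-x_2x_3^2+x_3^3$ with $o=(1:0:0)$.

For a line bundle $L$ on $E\times E$, we will use the exact Koszul sequence
\begin{equation}\label{eq:kos}
0\to L\otimes\NN^{-1}\to L^{\oplus2}\xrightarrow{(u_1,u_2)}L\otimes\NN\to0.
\end{equation}
In characteristic $p$, its pull-back under $F^e$ is the analogous sequence for $L^q$ and $(u_1^q,u_2^q)$.

\begin{proposition}\label{P:in}
If $k$ has characteristic $p$, then $y_1g^q\in I^{[q]}R_{x_1}$ for all $q$.
\end{proposition}

\begin{proof}
Let $U\subseteq E$ be the affine open set $x_1\neq0$. The line bundle $\OO(0,q+1)\otimes\NN^{-q}$ has degree three on each fiber of $U\times E\to U$. Its first higher direct image is therefore zero, whence so is its $H^1$ on $U\times E$. By the Koszul sequence of $(u_1^q,u_2^q)$, we can write
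\[
y_1y_3^qu_3^q=r_1u_1^q+r_2u_2^q\quad\text{with}\quad r_\nu\in H^0(U\times E,\OO(0,q+1))\subseteq R_{x_1}.
\]
Now multiply by $h^q$.
\end{proof}

The line bundle $\OO(N,1)\otimes\NN^{-1}$ has degree zero on the fibers just used. However large $N$ is, it has negative degree on the graph of multiplication by a sufficiently large integer. This is the source of the next result.

\begin{proposition}\label{P:out}
For each $M$ there is an integer $q_0$, depending only on $M$, with the following property. Suppose $k$ has characteristic $p$, and let $c\neq0$ and $s\notin\pr$ be elements of $R$ of total degree at most $M$. Then $c(sg)^q\notin I^{[q]}$ for all $q\geq q_0$.
\end{proposition}

\begin{proof}
We may assume that $k$ is algebraically closed. Suppose that $q>M$ and $c(sg)^q\in I^{[q]}$. Decompose $c$ and $s$ into bihomogeneous components $c_\alpha$ and $s_\beta$. The products $c_\alpha s_\beta^q$ have pairwise distinct bidegrees, and $I$ and $g$ are bihomogeneous. We may therefore assume that $c$ is bihomogeneous, of bidegree $(i,j)$ say, and that $s$ has bidegree $(N,0)$ and does not vanish at $o$.

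Put $L:=\OO(N,1)$ and $B:=L\otimes\NN^{-1}$. Let $\theta\in H^1(E\times E,B)$ be the image of $sy_3u_3$ under the connecting map of \eqref{eq:kos}. Cancelling $h^q$ from our assumption, we get
\begin{equation}\label{eq:kill}
c\cdot F^e(\theta)=0\quad\text{in}\quad H^1(E\times E,B^q\otimes\OO(i,j)).
\end{equation}

We first check that $\theta\neq0$. Otherwise $sy_3u_3=r_1u_1+r_2u_2$ with $r_\nu\in H^0(L)$. On the fiber $\Phi:=\{o\}\times E$, the section $u_\nu$ restricts to $y_\nu$. So $y_3^2$ would be a combination of $y_1$ and $y_2$, with linear forms as coefficients, on $E$. This is impossible because $E$ lies on no conic.

For $n\geq1$, let $C_n\cong E$ be the graph $\{(P,nP)\}$. We have $C_n^2=0$, $C_n\cdot\Phi=1$ and $B\cdot\Phi=0$. Moreover,
\begin{align*}
B^2&=18N-2(9N+9)=-18,\\
B\cdot C_n&=3N+3n^2-3(n+1)^2=-3(2n+1-N).
\end{align*}
Assume that $2n>N+2$. Then $B\cdot C_n<0$, and
\[
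(C_n-B)^2=6(2n+1-N)-18>0,\qquad(C_n-B)\cdot\Phi=1.
\]
Hence $C_n-B$ is ample on the abelian surface $E\times E$, and $H^1(B(-C_n))=0$ by the vanishing theorem in \cite[\S16]{Mu}, which holds in all characteristics. It follows that $\theta$ restricts to a non-zero class in $H^1(C_n,B|_{C_n})$.

The divisor of $c$ has intersection number $3j$ with $\Phi$, so it contains at most $3j$ of the curves $C_n$. We can therefore choose $n$, bounded in terms of $M$, such that $2n>N+2$ and $c|_{C_n}\neq0$. The divisor $Z$ of $c|_{C_n}$ has degree $3i+3n^2j$. If $q>4\deg Z$, then the restriction of \eqref{eq:kill} to $C_n$ contradicts Lemma~\ref{L:curve}, which applies to a curve of genus one for every $p$.
\end{proof}

\begin{theorem}\label{T:charp}
Let $k$ be a field of any prime characteristic, and let $R$, $I$, $g$ and $\pr$ be as in \S\ref{s:add}. Then $g\in(IR_{x_1})^*$, but for no $s\in R\setminus\pr$ does $sg$ lie in $I^*$, or even in $(I\widehat R)^*$, where $\widehat R$ is the completion at the irrelevant ideal. Moreover, $g$ is not in the plus closure of $IR_{x_1}$.
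\end{theorem}

\begin{proof}
The first assertion is Proposition~\ref{P:in}. The ring $\widehat R$ is a domain and becomes regular after inverting $x_1y_1$. Hence some power $c$ of $x_1y_1$ is a test element. If $sg\in(I\widehat R)^*$, then $c(sg)^q$ lies in $I^{[q]}\widehat R\cap R$ for all $q$. This intersection is $I^{[q]}$, since $I^{[q]}$ is homogeneous, and we have contradicted Proposition~\ref{P:out}.

Finally, plus closure commutes with localization and is contained in tight closure. So if $g$ were in the plus closure of $IR_{x_1}$, then some $x_1^Ng$ would lie in $I^*$, although $x_1\notin\pr$.
\end{proof}

\subsection*{Proof of Theorem~\ref{T:loc}}
Let $A:=\Z[1/3]$, and let $S_A$ be the model of $R_{x_1}$ over $A$ given by the same equations. By Proposition~\ref{P:in}, the element $g$ lies in the tight closure of $I$ in every closed fiber of $S_A$. Hence $g\in(IR_{x_1})^{*K}$ for every $K$.

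The homomorphism $S_A\to R_\pr\to\mathfrak D(R_\pr)$ is an ultraproduct of homomorphisms from $S_A$ to the approximations of $R_\pr$. By persistence, $g$ is in the generic tight closure of $IR_\pr$. By Proposition~\ref{P:in} again, $y_1\frob^m(g)\in\frob^m(I)\mathfrak D(R_\pr)$ for all $m$, so that $g$ is also in the non-standard tight closure.

Now let $s\in R\setminus\pr$, and take any Lefschetz hull $\ulim_wR_w$ of $R_\mm$ with coefficients in fields. Then $s_w\notin\pr_w$ for almost all $w$, and Theorem~\ref{T:charp} gives $s_wg\notin I_w^*$. Thus $sg$ is not in the generic tight closure of $IR_\mm$. Since $\C$ is isomorphic to an ultraproduct of the fields $\overline{\F}_p$, we may in particular take these fields as coefficients. Proposition~\ref{P:test} then shows that $sg\notin I^{*K}$.

Lastly, let $c\in R$ be non-zero. The approximations of $c$ and $s$ have bounded degree, and $p(w)$ exceeds the resulting bound $q_0$ of Proposition~\ref{P:out} for almost all $w$. By \L o\'s' Theorem,
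\[
c\,\frob^\varepsilon(sg)\notin\frob^\varepsilon(I)\mathfrak D(R_\mm)
\]
for every ultra-Frobenius $\frob^\varepsilon$. Every element of $R_\mm$ is a unit times an element of $R$, so $sg$ is not in the non-standard tight closure of $IR_\mm$.
\qed

\section{Syzygy Gaps}\label{s:gap}

In this section, $k$ is a perfect field of odd characteristic $p$, and $\lambda\in k\setminus\{0,-1\}$. We define $D$, $J$, $a$ and $b$ over $k$ by the formulas \eqref{eq:D}. Put $X_i:=x_i^8$ and $T:=k[X_1,X_2]$, so that
\[
X_3=-X_1-X_2,\qquad X_4=X_1-\lambda X_2.
\]
These four linear forms are pairwise independent. Hence $C:=\operatorname{Proj}D$ is a smooth complete intersection curve, whose genus does not depend on $p$, and $D$ is a geometrically normal domain. As a $T$-module, $D$ is free on the monomials in the $x_i$ all of whose exponents are less than $8$.

\subsection{Han's theorem}
For a triple $n=(n_1,n_2,n_3)$ of positive integers, let $H_n$ be the ideal $(X_1^{n_1},X_2^{n_2},X_3^{n_3})$ of $T$. The syzygies of these three forms constitute a free module. It has a basis $\sigma_1,\sigma_2$ of degrees $d_1\leq d_2$, with $d_1+d_2=n_1+n_2+n_3$. The \emph{syzygy gap} is $\delta(n):=d_2-d_1$. For each $d$, the connecting map gives an embedding
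\begin{equation}\label{eq:conn}
(T/H_n)_d\hookrightarrow H^1(\PP^1,\OO(d-d_1))\oplus H^1(\PP^1,\OO(d-d_2)),
\end{equation}
which is bijective if $d\geq n_i-1$ for all $i$.

We use the following result of Han \cite{Han}; see \cite{Mo} for a published proof. Distances are measured in the norm $|v|:=|v_1|+|v_2|+|v_3|$. The function $\delta$ extends to all triples of non-negative real numbers in such a way that
\[
\delta(pv)=p\,\delta(v)\quad\text{and}\quad|\delta(v)-\delta(v')|\leq|v-v'|.
\]
Suppose that the entries of $v$ satisfy the triangle inequalities. For $s\in\Z$, let $\Delta_s$ be the distance from $p^sv$ to the set of integer triples with odd sum. If $\Delta_s\geq1$ for all $s$, then $\delta(v)=0$. Otherwise $\delta(v)=p^{-s}(1-\Delta_s)$, where $s$ is least with $\Delta_s<1$.

We apply this to $v:=(5/4,5/4,7/4)$. One has $\Delta_s>1$ for $s<0$. For $s\geq0$, the number $\Delta_s$ depends only on $\pm p^s$ modulo $8$, because $8v\in(2\Z)^3$. It equals $5/4$ if $p^s\equiv\pm1$. It equals $3/4$ if $p^s\equiv\pm3$, the point $3v$ being at that distance from $(4,4,5)$. Therefore
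\begin{equation}\label{eq:delta}
\delta(v)=\begin{cases}0&\text{if }p\equiv\pm1\pmod8,\\ 1/(4p)&\text{if }p\equiv\pm3\pmod 8.\end{cases}
\end{equation}

\begin{proposition}\label{P:line}
For every odd $p$, some non-trivial $k$-linear combination of $a$ and $b$ lies in $J^*$.
\end{proposition}

\begin{proof}
Suppose first that $p\equiv\pm1\pmod8$. Given $q$, let $n$ be obtained by rounding up the entries of $qv$. Then $H_n\subseteq J^{[q]}$. By \eqref{eq:delta} we have $\delta(n)\leq3$, whence $d_2\leq17q/8+3$. So by \eqref{eq:conn}, the ideal $H_n$ contains all forms in $T$ of degree at least $17q/8+2$. On the other hand, $a^q$ is a multiple of a form in $T$ of degree
\[
q+(q-1)/2+\lfloor5q/8\rfloor\geq17q/8-2.
\]
Thus $X_1^4a^q\in J^{[q]}$ for all $q$, so that $a\in J^*$.

Now suppose that $p\equiv\pm3\pmod8$. Put $m:=(p-1)/2$, and define $r$, $l$, $n$ and $d$ as follows:
\[
\renewcommand{\arraystretch}{1.4}
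\begin{array}{c|ccccc}
p\bmod8&r&l&n_1=n_2&n_3&d\\\hline
3&7&\frac{5p-7}8&\frac{5p+1}4&\frac{7p-1}4&\frac{17p-11}8\\
5&1&\frac{5p-1}8&\frac{5p+3}4&\frac{7p+1}4&\frac{17p-5}8
\end{array}
\]
In both cases $d=m+l+p$, and $x_3^4H_n\subseteq J^{[p]}$. For $\alpha,\beta\in k$, we have
\begin{equation}\label{eq:power}
(\alpha a+\beta b)^p=x_3^4x_4^r\cdot X_3^mX_4^l(\alpha^pX_1^p+\beta^pX_2^p).
\end{equation}
Since $|n-pv|\leq7/4$, formula \eqref{eq:delta} gives $\delta(n)\leq2$. As $n_1+n_2+n_3=2d+3$ is odd, we must have $d_1=d+1$ and $d_2=d+2$. Hence \eqref{eq:conn} is a bijection, and gives a surjective linear map
\begin{equation}\label{eq:phi}
\varphi\colon T_d\to H^1(\PP^1,\OO(-2))\cong k
\end{equation}
with kernel $(H_n)_d$. Because $k$ is perfect, we can choose $(\alpha,\beta)\neq(0,0)$ so that $\varphi$ kills the form in \eqref{eq:power}. Then $(\alpha a+\beta b)^p\in J^{[p]}$.
\end{proof}

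For the rest of this section we assume that $p\equiv3\pmod8$, and keep the notation of the last proof. The map $\varphi$ is defined over $\F_p$ and does not involve $\lambda$. With $\Lambda$ an indeterminate, define two polynomials in $\F_p[\Lambda]$ by
\[
P:=\varphi\bigl(X_3^mX_1^p(X_1-\Lambda X_2)^l\bigr),\qquad Q:=\varphi\bigl(X_3^mX_2^p(X_1-\Lambda X_2)^l\bigr).
\]
By \eqref{eq:power}, if $\rho\in k$ satisfies $P(\lambda)=\rho^pQ(\lambda)$, then
\begin{equation}\label{eq:rho}
(a-\rho b)^p\in J^{[p]}.
\end{equation}

\begin{lemma}\label{L:order}
Both $P$ and $Q$ are non-zero, and the order of $P/Q$ at $\Lambda=0$ lies strictly between $0$ and $p$.
\end{lemma}

\begin{proof}
Put $\kappa:=(p+1)/4$ and $\nu:=l-\kappa+1=(3p-1)/8$. Then
\[
n_1=n_2=p+\kappa,\qquad n_3=m+p+\kappa,\qquad\kappa\leq\nu,\qquad l<2\nu,\qquad l<p.
\]
Expand the $l$-th power. Since $\varphi$ kills the multiples of $X_1^{p+\kappa}$, the polynomial $P$ is divisible by $\Lambda^\nu$. Since it kills the multiples of $X_2^{p+\kappa}$, we have $\deg Q<\kappa$. Finally, $X_1^p+X_2^p=-X_3^p$ and $X_1-\Lambda X_2=-X_3-(1+\Lambda)X_2$. As $\varphi$ kills the multiples of $X_3^{m+p+\kappa}$, the sum $P+Q$ is divisible by $(1+\Lambda)^\nu$.

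If $P=0$, then $Q$ has degree less than $\nu$ and is divisible by $(1+\Lambda)^\nu$, so $Q=0$. If $Q=0$, then $P$ has degree less than $2\nu$ and is divisible by $\Lambda^\nu(1+\Lambda)^\nu$, so $P=0$. Suppose that both vanish. The binomial coefficients $\binom lj$ are non-zero in $\F_p$, so $\varphi$ kills $X_3^mX_i^pT_l$ for $i=1,2$. Since $d\geq2p-1$, we have
\[
T_d=X_1^pT_{m+l}+X_2^pT_{m+l}.
\]
Since $m+l\geq m+\kappa-1$, we have $T_{m+l}\subseteq(X_i^\kappa,X_3^m)$ for $i=1,2$. Together, these force $\varphi=0$, a contradiction.

Hence $P$ and $Q$ are non-zero, and $\ord Q<\kappa\leq\nu\leq\ord P\leq l<p$.
\end{proof}

\begin{proposition}\label{P:b}
If $p$ is sufficiently large, $k$ is algebraically closed and $Q(\lambda)\neq0$, then $b\notin J^*$.
\end{proposition}

\begin{proof}
Let $\mathcal S$ be the bundle of syzygies of $(x_1^{10},x_2^{10},x_3^{14})$ on $C$, twisted by $17$, and let $\theta\in H^1(C,\mathcal S)$ be the image of $b$ under the connecting map. If $b\in J^*$, then some non-zero homogeneous $c\in D$ satisfies $c\cdot F^e(\theta)=0$ for all large $e$. We will construct a map $F^*\mathcal S\to\OO_C(-1)$ taking $F(\theta)$ to a non-zero class $\theta'$. Then $c\cdot F^{e-1}(\theta')=0$ for all large $e$, contrary to Lemma~\ref{L:curve}.

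The bundle $F^*\mathcal S$ consists of the syzygies of $G:=(x_1^{10p},x_2^{10p},x_3^{14p})$, twisted by $17p$. Put $G_0:=(X_1^{n_1},X_2^{n_2},X_3^{n_3})$. For a triple $A=(A_1,A_2,A_3)$, define
\[
j(A):=(x_1^2x_3^2A_1,\ x_2^2x_3^2A_2,\ A_3).
\]
Since $8n_1=10p+2$ and $8n_3=14p-2$, the scalar products satisfy
\begin{equation}\label{eq:j}
j(A)\cdot G=x_3^2\,(A\cdot G_0).
\end{equation}
In particular, $j$ takes syzygies of $G_0$ to syzygies of $G$.

The cross product of two local syzygies $A,A'$ of $G$ is a multiple $[A,A']\,G$ of $G$. Define $[\ ,\ ]_0$ in the same way for $G_0$. Comparing third components, we find
\begin{equation}\label{eq:cross}
[j(A),j(A')]=x_1^2x_2^2x_3^2\,[A,A']_0.
\end{equation}
The syzygy $j(\sigma_1)$ has degree $8(d+1)+2=17p-1$, and the degrees of the entries of $G$ add up to $34p$. So $[j(\sigma_1),\cdot\,]$ is a map $F^*\mathcal S\to\OO_C(-1)$. By the Hilbert--Burch theorem, $[\sigma_1,\sigma_2]_0$ is a non-zero constant. Hence, up to a non-zero scalar, $[\sigma_1,\cdot\,]_0$ is the projection onto the summand generated by $\sigma_2$.

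By \eqref{eq:power}, we have $b^p=x_3^4x_4^7b_0$, where $b_0\in T_d$ and $\varphi(b_0)=Q(\lambda)$. Let $\omega$ be a \v Cech cocycle of syzygies of $G_0$, on the standard covering of $\PP^1$, representing the image of $b_0$ under the connecting map. By \eqref{eq:j}, the class $F(\theta)$ is represented by $x_3^2x_4^7\,j(\omega)$. By \eqref{eq:cross}, its image $\theta'$ is therefore a non-zero scalar multiple of
\[
x_1^2x_2^2x_3^4x_4^7\cdot Q(\lambda)\,\eta,
\]
where $\eta$ generates $H^1(\PP^1,\OO(-2))$. The displayed monomial belongs to our basis of $D$ over $T$. It thus spans a direct summand $\OO(-2)$ of the direct image of $\OO_C(-1)$ on $\PP^1$, and so $\theta'\neq0$.
\end{proof}

\section{Dependence on the Ground Field}\label{s:field}

It remains to build a hull that detects the divisors $t^p=-P(\lambda)/Q(\lambda)$. Let $W$ be the set of primes $p\equiv3\pmod8$, endowed with a non-principal ultrafilter. For $p\in W$, let $k_p$ be an algebraic closure of the rational function field $\F_p(\lambda_p)$. With $P$ and $Q$ the polynomials attached to $p$ in \S\ref{s:gap}, put
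\[
\rho_p:=\bigl(P(\lambda_p)/Q(\lambda_p)\bigr)^{1/p}\in k_p,\qquad V_p:=k_p[[\tau]],\qquad t_p:=\tau-\rho_p\in V_p.
\]

\begin{proposition}\label{P:iota}
If $\lambda,t\in\C$ are algebraically independent, then there is a homomorphism $\iota\colon\C\to\ulim_pV_p$ sending $\lambda$ to $\ulim_p\lambda_p$ and $t$ to $\ulim_pt_p$.
\end{proposition}

\begin{proof}
Extend the $\lambda_p$-adic valuation to $k_p$, normalized so that $\lambda_p$ has value one. By Lemma~\ref{L:order}, the value of $\rho_p$ is $j/p$ for some $0<j<p$. Let $s=\sum_is_i(\Lambda)Y^i$ be a non-zero polynomial with integer coefficients. Suppose that $p$ exceeds its degree and does not divide all its coefficients. Then the non-zero terms $s_i(\lambda_p)(-\rho_p)^i$ have pairwise distinct values modulo $\Z$, so their sum is non-zero. Therefore $s(\lambda_p,t_p)$ is a unit in $V_p$ for almost all $p$.

It follows that $\ulim_p\lambda_p$ and $\ulim_pt_p$ generate a purely transcendental subfield, of transcendence degree two, inside $\ulim_pV_p$. The latter ring is local and Henselian, with residue field $\ulim_pk_p$ of characteristic zero. By Zorn's Lemma and Hensel's Lemma, our subfield is contained in a field mapping isomorphically onto $\ulim_pk_p$. This field is algebraically closed and has the cardinality of the continuum. Hence it is isomorphic to $\C$, by an isomorphism that matches the two given pairs of algebraically independent elements.
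\end{proof}

\subsection*{Proof of Theorem~\ref{T:field}}
Let $K$ contain $\lambda$ and $t$. All data are defined over
\[
A:=\Z\Bigl[\lambda,t,\frac1{2\lambda(\lambda+1)}\Bigr]\subseteq K.
\]
Consider the fiber over a maximal ideal of $A$, with finite residue field $k$. By Proposition~\ref{P:line}, the images of $a$ and $b$ in $D/J^*$ span a $k$-vector space of dimension at most one. If $f\in J^*$, then $fb'\in(JR)^*\subseteq\id^*$. Otherwise $f$ spans that vector space, so that $b-\alpha f\in J^*$ for some $\alpha\in k$. In that case $fb'-\alpha ff'\in(J'R)^*$, and again $fb'\in\id^*$. As this holds in every closed fiber, we conclude that $fb'\in\id^{*K}$.

Suppose, towards a contradiction, that $fb'\in\id^{*\Q}$. Apply Proposition~\ref{P:hull} to the map $\iota$ of Proposition~\ref{P:iota}. The completion $\widehat R$ is a domain, since its associated graded ring is $R$. So Proposition~\ref{P:test} applies, and yields arbitrarily large primes $p\in W$ for which
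\[
fb'\in\id^*\quad\text{in}\quad R_p:=(D_p\otimes_{k_p}D_p')^\wedge[[\tau]].
\]
Here $D_p$ is the ring of \S\ref{s:gap} over $k_p$ with parameter $\lambda_p$, the completion is taken at the irrelevant ideal, and
\[
f=a+t_pb=(a-\rho_pb)+\tau b.
\]

The complete local domain $R_p$ becomes regular after inverting $x_1x_1'$. Hence some $c=(x_1x_1')^N$ is a test element, and $c(fb')^q\in\id^{[q]}$ for all $q$. Let $q\geq p$, and pass to the quotient
\[
R_p/(J^{[q]}R_p+J'^{[q]}R_p)=\bigl(D_p/J^{[q]}\otimes_{k_p}D_p'/J'^{[q]}\bigr)[[\tau]].
\]
By \eqref{eq:rho}, we have $f^q=\tau^qb^q$ in this ring, and likewise $f'^q=\tau^qb'^q$. So $\id^{[q]}$ becomes the ideal generated by $\tau^{2q}(bb')^q$, and this ideal contains $\tau^qc(bb')^q$. Taking the coefficient of $\tau^q$, we obtain
\[
x_1^Nb^q\otimes x_1'^Nb'^q=0\quad\text{in}\quad D_p/J^{[q]}\otimes_{k_p}D_p'/J'^{[q]}.
\]
Hence $x_1^Nb^q\in J^{[q]}$ for all $q\geq p$, which means that $b\in J^*$ in $D_p$. But $Q(\lambda_p)\neq0$ by Lemma~\ref{L:order}, because $\lambda_p$ is transcendental over $\F_p$. This contradicts Proposition~\ref{P:b}.
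\qed

\end{document}
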